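\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Q}{\overline{\mathbb Q}}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbf I}
\newcommand{\uu}{\mathfrak u}
\newcommand{\n}{{\boldsymbol n}}
\newcommand{\m}{{\boldsymbol m}}
\newcommand{\bl}{{\boldsymbol l}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\numberwithin{equation}{section}

\title{Algebraic independence of automatic continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

In this note we prove that non-periodic continued fractions generated by finite automata in pairwise multiplicatively independent bases are algebraically independent. This is the counterpart for continued fractions of a theorem of Adamczewski and Faverjon on digit expansions \cite[Theorem~1.1(ii)]{AF}, and one step of the proof loosely adapts an idea from their addendum \cite{AFadd}.

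Let $\rho>1$ be a real number. We call a sequence of integers \emph{$\rho$-substitutive} if it is the letter-to-letter image of an infinite fixed point of a morphism $\sigma$, on a finite alphabet, such that $|\sigma^n(a)|\asymp\rho^n$ for every letter $a$. Every $q$-automatic sequence is $q$-substitutive \cite[Chapter~6]{AS}. A fixed point of a primitive morphism with Perron eigenvalue $\rho$ is $\rho$-substitutive. Two real numbers $\rho,\rho'>1$ are multiplicatively independent if $\log\rho/\log\rho'$ is irrational.

\begin{thm}\label{thm:main}
Let $\rho_1,\ldots,\rho_r>1$ be pairwise multiplicatively independent real numbers. For each $i$, let $\xi_i\in(0,1)$ be a real number whose sequence of partial quotients, or whose sequence of digits in some integer base, is $\rho_i$-substitutive and not eventually periodic. Then $\xi_1,\ldots,\xi_r$ are algebraically independent over $\Q$.
\end{thm}

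For continued fractions, the case $r=1$ is due to Bugeaud \cite{Bu13}, after Queff\'elec \cite{Qu} had treated the Thue--Morse word, and Allouche, Davison, Queff\'elec and Zamboni \cite{ADQZ} the Sturmian words. Their method, based on the Subspace Theorem, deals with one number at a time. The results of Mahler's method \cite{AF,AFadd,AFdisj,Br} deal with several numbers, but these have to be values of Mahler functions, which is known only for very special automatic continued fractions. To our knowledge, the problem was open for $r=2$, even for the two continued fractions given by the Thue--Morse and the Fibonacci words on $\{1,2\}$. Theorem~\ref{thm:main} shows that these two numbers are algebraically independent. It also applies to three continued fractions that are $2$-, $3$- and $6$-automatic, although $2$, $3$ and $6$ are not globally independent.

Some assumption on the $\rho_i$ is needed: both the ternary expansion and the continued fraction of $\sum_{n\ge 0}3^{-2^n}$ are $2$-automatic (see \cite{Sh} and \cite[Section~6.5]{AS}). We prove nothing about continued fractions with multiplicatively dependent $\rho_i$.

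Our second result compares continued fractions with values of Mahler functions. An \emph{$M_q$-function} is a series $f\in\Q[[z]]$ such that $f(z),f(z^q),f(z^{q^2}),\ldots$ are linearly dependent over $\Q(z)$. An \emph{$M_q$-value} is the value of such a function at an algebraic point $\alpha$, $0<|\alpha|<1$, that is not a pole.

\begin{thm}\label{thm:M}
Let $\xi\in(0,1)$ be a real number whose sequence of partial quotients is $\rho$-substitutive and not eventually periodic. Then $\xi$ is transcendental over the field generated by all $M_q$-values, where $q\ge2$ ranges over the integers multiplicatively independent of $\rho$.
\end{thm}

For example, the Fibonacci continued fraction is transcendental over the field generated by all values of all $M$-functions. In particular, its expansion is automatic in no integer base.

Both theorems follow from a statement about orbits of arbitrary rational maps. We let $h(x)$ denote the absolute logarithmic height of $(1:x_1:\cdots:x_d)$, for $x\in\Q^d$.

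\begin{defi}\label{def}
A complex number $\xi$ \emph{has rate $\rho$} if there exist a number field $\K\subset\mathbb C$, a sequence $(x(n))_{n\ge0}$ in $\K^d$, polynomials $A_1,\ldots,A_d,B$ and $F_1,F_2,\ldots$ in $\K[X_1,\ldots,X_d]$, and real numbers $c,C>0$ with the following properties.
\begin{itemize}
\item[(i)] For all $n$, $B(x(n))\ne0$ and $x(n+1)=T(x(n))$, where $T:=(A_1/B,\ldots,A_d/B)$.
\item[(ii)] For all $n$, $h(x(n))\le C\rho^n$.
\item[(iii)] For all $j\ge1$, we have $\deg F_j\le Cj$, and $|\xi-F_j(x(n))|\le e^{-cj\rho^n}$ when $n$ is large enough with respect to $j$.
\end{itemize}
A sequence satisfying (i) and (ii) is an \emph{orbit of rate $\rho$}. We let $\I_\rho$ denote the set of numbers that have rate $\rho^\ell$ for some integer $\ell\ge1$.
\end{defi}

Replacing $x(n)$ with $x(\ell n)$ shows that a number of rate $\rho$ also has rate $\rho^\ell$. Concatenating orbits shows that finitely many numbers of rate $\rho$ can be defined by a single orbit. It follows that $\I_\rho$ is a $\Q$-algebra, and that $\I_\rho=\I_{\rho'}$ when $\rho$ and $\rho'$ are multiplicatively dependent.

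\begin{thm}\label{thm:general}
If $\rho_1,\ldots,\rho_r>1$ are pairwise multiplicatively independent, then the algebras $\I_{\rho_1},\ldots,\I_{\rho_r}$ are linearly disjoint over $\Q$. That is, the multiplication map $\I_{\rho_1}\otimes_{\Q}\cdots\otimes_{\Q}\I_{\rho_r}\to\mathbb C$ is injective.
\end{thm}

For $M$-values, this is contained in \cite[Theorem~1.1]{AFdisj}, which rests on the purity theorem of \cite{AF}. There the underlying dynamics is monomial and the proof uses the Subspace Theorem. Here $T$ is arbitrary, and Liouville's inequality is the only Diophantine tool in the proof of Theorem~\ref{thm:general}.

\medskip

In \cite{AFadd}, pairwise independence is turned into joint independence in two steps. All the numbers are first placed in one system in several variables. The blocks of this system are then split off one at a time, each time taking a block whose direction is extremal in a cone. We make an analogous extremal choice in the last step of the proof of Proposition~\ref{prop:free}, with growth rates in place of directions: the extremal block is the one whose height grows fastest.

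We also borrow several other ideas. The auxiliary function in Lemma~\ref{lem:transfer} is a version of the one in \cite{AF,AFnew}. For $M$-values at a common point, the inequality of Lemma~\ref{lem:liouville} is the main result of \cite{AFliou}. Recurrence near a line of $\mathbb R^r$ is used in \cite{AF}, and density arguments are combined with Noetherianity in \cite{BGT}. The growth of heights is related to difference fields in \cite{CH}.

\section{Proof of Theorem \ref{thm:general}}

We freely use the elementary properties of heights \cite[Chapter~3]{Wa}. Finitely generated extensions of a field are \emph{free} if the transcendence degree of their compositum is the sum of their transcendence degrees. Over an algebraically closed field, free extensions are linearly disjoint \cite[Chapter~VIII, Theorem~4.12]{La}.

\subsection{Auxiliary results}

Let $\uu$ be a nonprincipal ultrafilter on a countable set, and let $N$ be a positive function on this set that tends to infinity along $\uu$. A \emph{germ} is a class of complex-valued functions modulo equality on an element of $\uu$. Germs form an algebraically closed field containing $\mathbb C$. For a germ $y$, set
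$$
v(y):=-\lim_\uu\frac{\log|y|}{N}\in[-\infty,+\infty]\,.
$$
On the ring of germs with $v>-\infty$, we have $v(yy')=v(y)+v(y')$ and $v(y+y')\ge\min(v(y),v(y'))$.

Let $\Omega$ be the set of germs whose values are algebraic numbers of bounded degree and of height $O(N)$. Let $\E\subset\Omega$ be the subset defined by $\lim_\uu h(y)/N=0$. Both are algebraically closed fields. Liouville's inequality, $|\log|\alpha||\le[\mathbb Q(\alpha):\mathbb Q]\,h(\alpha)$ for $\alpha\in\Q\setminus\{0\}$, shows that $v$ is a real valuation on $\Omega$ that is trivial on $\E$. It also shows that, for every $x\in\Omega^d$ and every number field $\K$, there is a real number $C_1>0$ such that
\begin{equation}\label{eq:liou}
|v(P(x))|\le C_1\deg P\qquad\text{for all }P\in\K[X]\text{ with }P(x)\ne0\,.
\end{equation}

We begin with a standard construction on valuations.

\begin{lem}\label{lem:tensor}
Let $\E_0$ be an algebraically closed subfield of $\E$. Let $x_1,\ldots,x_r$ be tuples of elements of $\Omega$ such that $\E_0(x_1),\ldots,\E_0(x_r)$ are free over $\E_0$. Then there is a valuation $v_0$ on $R:=\E_0[x_1,\ldots,x_r]$ with the following properties.
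\begin{itemize}
\item[\rm(a)] We have $v_0\le v$, with equality on each ring $R_i:=\E_0[x_i]$.
\item[\rm(b)] Let $V_i\subset R_i$, $1\le i\le r$, be finite-dimensional $\E_0$-subspaces such that $v\le M$ on $V_i\setminus\{0\}$. Then $v_0\le rM$ on the nonzero elements of $V_1\otimes\cdots\otimes V_r\subset R$.
\end{itemize}
\end{lem}

\begin{proof}
By linear disjointness, $R=R_1\otimes_{\E_0}\cdots\otimes_{\E_0}R_r$. The graded $\E_0$-algebra $\gr R_i:=\bigoplus_{t\in\mathbb R}\{v\ge t\}/\{v>t\}$ is an integral domain. Call a family of nonzero elements $b_a\in R_i$ \emph{orthogonal} if $v(\sum e_ab_a)=\min\{v(b_a):e_a\ne0\}$ for all $e_a\in\E_0$. This means that their initial forms are linearly independent in $\gr R_i$. In a finite-dimensional subspace of $R_i$, the sets $\{v\ge t\}$ form a finite flag. Hence every orthogonal family in such a subspace extends to an orthogonal basis.

For $f\in R$, let $v_0(f)$ be the supremum of the real numbers $t$ such that $f$ is a sum of products $f_1\cdots f_r$ with $f_i\in R_i$ and $\sum_iv(f_i)\ge t$. This defines a ring filtration, and $v_0\le v$. Suppose that $f\in V_1\otimes\cdots\otimes V_r$ is expanded in the products $b_1\cdots b_r$ of elements of orthogonal bases of the $V_i$. Since these bases extend to any larger finite-dimensional subspaces, $v_0(f)$ is the least value of $\sum_iv(b_i)$ among the products that occur.

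This gives (a) and (b), and identifies the graded ring of $v_0$ with $\gr R_1\otimes_{\E_0}\cdots\otimes_{\E_0}\gr R_r$. A tensor product of integral domains over an algebraically closed field is an integral domain. Hence $v_0$ is a valuation.
\end{proof}

The next lemma contains the transcendence argument. Given $x\in\Omega^d$, we say that a germ $\xi$ is \emph{expandable over $x$} if there are a number field $\K$, real numbers $c,C>0$, and polynomials $F_j\in\K[X]$, with $F_0=0$, such that
$$
\deg F_j\le Cj\quad\text{and}\quad v(\xi-F_j(x))\ge cj\qquad(j\ge0)\,.
$$

\begin{lem}\label{lem:transfer}
Let $\E_0,x_1,\ldots,x_r$ be as in Lemma~\ref{lem:tensor}. For each $i$, let $\xi_{i,1},\ldots,\xi_{i,s_i}$ be germs that are expandable over $x_i$, and assume that
\begin{equation}\label{eq:hyp}
v\Big(\sum_l\lambda_l\xi_{i,l}\Big)<\infty\qquad\text{for every nonzero }\lambda\in\E_0^{s_i}\,.
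\end{equation}
Then, for every nonzero family of algebraic numbers $a_\bl$, $\bl=(l_1,\ldots,l_r)$, the germ $\Xi:=\sum_\bl a_\bl\,\xi_{1,l_1}\cdots\xi_{r,l_r}$ satisfies $v(\Xi)<\infty$.
\end{lem}

\begin{proof}
Assume that $v(\Xi)=\infty$. Let $F_{i,l,j}$ be the polynomials attached to $\xi_{i,l}$. We may use the same $\K$, $c$ and $C$ for all these germs, with $C$ an integer and $a_\bl\in\K$. Let $x:=(x_1,\ldots,x_r)$, let $C_1$ be as in \eqref{eq:liou}, and let $v_0$ be given by Lemma~\ref{lem:tensor}. Set
$$
f_J:=\sum_\bl a_\bl\,F_{1,l_1,J}(x_1)\cdots F_{r,l_r,J}(x_r)\,.
$$
Since $v(f_J-\Xi)\ge cJ$, we have $v(f_J)\ge cJ$.

We first bound $v_0(f_J)$. The left-hand side of \eqref{eq:hyp} takes finitely many values, because the sets where it is at least $t$ form a chain of subspaces. Let $M\ge0$ be an upper bound for these values, for all $i$. If $cJ>M$, then $v(\sum_l\lambda_lF_{i,l,J}(x_i))\le M$ for every nonzero $\lambda\in\E_0^{s_i}$. In particular, for each $i$ the elements $F_{i,l,J}(x_i)$ are linearly independent over $\E_0$, so that $f_J\ne0$. Lemma~\ref{lem:tensor}(b) then gives
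\begin{equation}\label{eq:v0f}
v_0(f_J)\le rM\,.
\end{equation}

We now construct the auxiliary function. Let $W_L$ be the $\K$-space of the germs $P(x)$ with $P\in\K[X]$ and $\deg P\le L$. Both $v$ and $v_0$ are at least $-C_1L$ on $W_L$, since this holds for monomials. For large $L$, $\dim_\K W_L$ is a polynomial in $L$, say of degree $e$. Consider the formal series
$$
G_{i,l}:=\sum_{j\ge0}(F_{i,l,j+1}-F_{i,l,j})(x_i)\,t^j\qquad\text{and}\qquad G:=\sum_\bl a_\bl\,G_{1,l_1}\cdots G_{r,l_r}\,.
$$
The coefficient of $t^j$ in $G_{i,l}$ lies in $W_{C(j+1)}$ and satisfies $v_0\ge cj$. For $m\ge0$, let $[G^m]_J$ be the sum of the coefficients of $1,t,\ldots,t^{J-1}$ in $G^m$. Expanding the products, we obtain
\begin{equation}\label{eq:trunc}
[G^m]_J\in W_{C(J+rm)}\qquad\text{and}\qquad v_0\big(f_J^m-[G^m]_J\big)\ge cJ\,.
\end{equation}

Fix integers $\kappa>2C_1/c$ and $\delta>(2+C\kappa)^e$. Let $L$ be a large integer, and set $J:=\kappa L$. By \eqref{eq:trunc}, the $\K$-linear map
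$$
(P_0,\ldots,P_\delta)\longmapsto\sum_{m=0}^\delta P_m[G^m]_J
$$
sends $W_L^{\delta+1}$ into $W_{(2+C\kappa)L}$. By the choice of $\delta$, it has a nonzero element $(P_0,\ldots,P_\delta)$ in its kernel. Hence $v_0(\sum_mP_mf_J^m)\ge cJ-C_1L$.

Let $m_0$ be the least index with $P_{m_0}\ne0$, and set $\Theta:=\sum_{m\ge m_0}P_mf_J^{m-m_0}$. As $v_0$ is a valuation, \eqref{eq:v0f} yields
$$
v(\Theta)\ge v_0(\Theta)\ge cJ-C_1L-\delta rM\,.
$$
Furthermore, $v(\Theta-P_{m_0})\ge cJ-C_1L$, because $v(f_J)\ge cJ$. Therefore
$$
v(P_{m_0})\ge(c\kappa-C_1)L-\delta rM\,.
$$
For large $L$ the right-hand side exceeds $C_1L$, contrary to \eqref{eq:liou}.
\end{proof}

Our last lemma is a Liouville-type inequality. It will allow us to check \eqref{eq:hyp} with $\E_0=\E$.

\begin{lem}\label{lem:liouville}
Let $\xi_1,\ldots,\xi_s$ be numbers of rate $\rho$ that are linearly independent over $\Q$, and let $D\ge1$. There is an integer $J\ge1$ such that
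$$
|\lambda_1\xi_1+\cdots+\lambda_s\xi_s|>e^{-J\rho^n}
$$
whenever $n\ge J$ and $\lambda$ is a nonzero vector of algebraic numbers of degree at most $D$ with $h(\lambda)\le\rho^n/J$.
\end{lem}

\begin{proof}
Let $(x(n))$ be an orbit defining all the $\xi_l$. Choose a subfamily $y$ of the coordinates of $x$, of largest possible cardinality $e\ge0$, such that no nonzero polynomial vanishes at all the points $y(n)$. Then no nonzero polynomial vanishes at $y(n)$ for all large $n$.

We claim that for every $L$ there is an integer $S$ such that, for all $n$, no nonzero $Q\in\Q[Y]$ of degree at most $L$ vanishes at all of $y(n),\ldots,y(n+S)$. Indeed, the iterate $T^t$ can be written with a common denominator $B_t$ that does not vanish on the orbit. Thus
$$
B_t(x(n))^LQ(y(n+t))=H_t(\boldsymbol q,x(n))\,,
$$
where $\boldsymbol q$ is the vector of coefficients of $Q$, and $H_t$ is a polynomial that depends neither on $Q$ nor on $n$. By Hilbert's basis theorem, there is an $S$ such that all the $H_t$ lie in the ideal generated by $H_0,\ldots,H_S$. If $Q$ vanishes at $y(n),\ldots,y(n+S)$, it therefore vanishes at $y(n+t)$ for all $t\ge0$. This proves the claim.

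Suppose that the lemma fails for every $J$. Let $Q_1,Q_2,\ldots$ enumerate the nonzero elements of $\Q[Y,\Lambda_1,\ldots,\Lambda_s]$. Given $\nu\ge1$, let $S$ be associated with $L:=\deg Q_1+\cdots+\deg Q_\nu$. Take a counterexample $(n,\lambda^{(\nu)})$ for some $J\ge\nu\rho^S$. Apply the claim to the product of those polynomials $Q_a(Y,\lambda^{(\nu)})$, $a\le\nu$, that are nonzero. We find $n_\nu\in[n,n+S]$ such that none of them vanishes at $y(n_\nu)$. Moreover,
$$
n_\nu\ge\nu\,,\qquad h(\lambda^{(\nu)})\le\rho^{n_\nu}/\nu\,,\qquad\Big|\sum_l\lambda^{(\nu)}_l\xi_l\Big|\le e^{-\nu\rho^{n_\nu}}\,.
$$

Take any nonprincipal ultrafilter on the indices $\nu$, and set $N:=\rho^{n_\nu}$. Let $x$, $y$ and $\lambda$ denote the germs of $x(n_\nu)$, $y(n_\nu)$ and $\lambda^{(\nu)}$. Then $\lambda$ is a nonzero element of $\E^s$, and $v(\sum_l\lambda_l\xi_l)=\infty$. By the choice of $n_\nu$, the family $y$ is algebraically independent over $\Q(\lambda)$. By the maximality of $e$, we have $\trdeg_{\Q}\Q(x)\le e$. Hence $\Q(x)$ and $\Q(\lambda)$ are free over $\Q$.

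We apply Lemma~\ref{lem:transfer} with $\E_0=\Q$, $x_1=x$ and $x_2=\lambda$. The first family of germs consists of the constants $\xi_1,\ldots,\xi_s$. The second is a basis of the $\Q$-span of the $\lambda_l$, chosen among them. These germs are expandable, and all nontrivial $\Q$-linear combinations within either family satisfy $v=0$. We get $v(\sum_l\lambda_l\xi_l)<\infty$, a contradiction.
\end{proof}

\subsection{Existence of a suitable ultrafilter}

Given $\rho_1,\ldots,\rho_r>1$ and $\theta>0$, we consider the strip
$$
\Sigma_\theta:=\{\n\in\N^r:\ |n_i\log\rho_i-n_j\log\rho_j|\le\theta\text{ for all }i,j\}\,,
$$
and we set $N(\n):=\rho_1^{n_1}$. On a strip, $\rho_i^{n_i}\asymp N$ for all $i$, and each projection $\n\mapsto n_i$ has fibres of bounded cardinality. The following proposition is the only place where the independence of the $\rho_i$ is used.

\begin{prop}\label{prop:free}
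Let $\rho_1,\ldots,\rho_r>1$ be pairwise multiplicatively independent. For each $i$, let $(x_i(n))_{n\ge0}$ be an orbit of rate $\rho_i$. Then there is a nonprincipal ultrafilter $\uu$ on $\N^r$ with the following properties.
\begin{itemize}
\item[\rm(a)] It contains a strip $\Sigma_\theta$.
\item[\rm(b)] If $x_i$ denotes the germ of $\n\mapsto x_i(n_i)$, then the fields $\E(x_1),\ldots,\E(x_r)$ are free over $\E$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\K$ be a number field over which all the orbits and maps are defined, and write $x(\n):=(x_1(n_1),\ldots,x_r(n_r))$. Let $\mathcal U$ be the set of ultrafilters that contain a strip. For a subset $A$ of a strip, the set $\overline A:=\{\uu:A\in\uu\}$ is compact and open in the Stone--\v Cech compactification of $\N^r$. Set
$$
\mu(\overline A):=\lim_{X}\frac1X\,\#\{\n\in A:n_1\le X\}\,,
$$
the limit being taken along a fixed nonprincipal ultrafilter on the positive integers. This set function is finitely additive, hence countably additive by compactness. It extends to a measure $\mu$ on the $\sigma$-algebra of subsets of $\mathcal U$ generated by the sets $\overline A$.

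Every $\overline{\Sigma_\theta}$ has finite measure, which is positive if $\theta\ge\max_i\log\rho_i$. The principal ultrafilters form a null set. For $\m\in\N^r$, let $\uu+\m$ be the image of $\uu$ under $\n\mapsto\n+\m$. The map $\uu\mapsto\uu+\m$ is injective, and sends each measurable set to a measurable set of the same measure.

Let $y$ be a nonempty subfamily of the coordinates of $x$, and let $D\ge1$. Among the nonzero polynomials over $\K$ of degree at most $D$ that vanish at $y(\n)$, choose one, $Q_{y,D}(\n)$, whose vector of coefficients has least height. Let $\omega_{y,D}(\n)$ be this height. Then, for a nonprincipal $\uu\in\mathcal U$,
\begin{equation}\label{eq:omega}
\begin{array}{c}
\text{the germ $y$ is a zero of a nonzero polynomial over $\E$}\\
\text{of degree at most $D$ if and only if $\lim_\uu\omega_{y,D}/N=0$.}
\end{array}
\end{equation}
The condition is clearly sufficient. For the converse, we normalize one coefficient of the polynomial to be $1$ and take, at each $\n$, the trace to $\K$ from the field generated by the coefficients. As the values of $y$ lie in $\K$, this gives a nonzero polynomial of degree at most $D$ that vanishes at $y$, and whose coefficients belong to $\E$ and take their values in $\K$.

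\medskip
\emph{Step 1: a null set.} Suppose that $y$ is a subfamily of $x_i$. Then $\omega_{y,D}$ depends only on $n_i$, and we set $g(n_i):=\omega_{y,D}(\n)/\rho_i^{n_i}$. We show that almost every $\uu$ satisfies
\begin{equation}\label{eq:rec}
\lim_{s\to\infty}\ \lim_\uu\ g(n_i+sm)=0\quad\Longrightarrow\quad\lim_\uu g(n_i)=0
\end{equation}
for all such $i,y,D$ and all $m\ge1$.

If \eqref{eq:rec} fails, there are a rational number $\varepsilon>0$, a positive multiple $m'$ of $m$, and an integer $\theta$ such that, for every $S\ge1$, $\uu$ contains
$$
A_S:=\{\n\in\Sigma_\theta:\ g(n_i)>\varepsilon>g(n_i+sm')\text{ for }1\le s\le S\}\,.
$$
The translates by $0,m',\ldots,Sm'$ of the $i$th projection of $A_S$ are pairwise disjoint. This projection thus has upper density at most $1/S$, and $\mu(\overline{A_S})=O(1/S)$. So $\bigcap_S\overline{A_S}$ is a null set. There are only countably many choices of the parameters, and our assertion follows.

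\medskip
\emph{Step 2: choice of $\uu$.} We attach three data to a nonprincipal $\uu\in\mathcal U$. The first is the set $\mathcal D$ of those subfamilies $y$ of $x$ whose germs are algebraically dependent over $\E$. The second is the least $D\ge1$ such that $\lim_\uu\omega_{y,D}/N=0$ for all $y\in\mathcal D$. Let $w(\n)$ list the coefficients of the polynomials $Q_{y,D}(\n)$, $y\in\mathcal D$. The function $w$ depends only on $(\mathcal D,D)$, and its germ has coordinates in $\E$. The third datum is the ideal $\mathfrak P$ of the algebraic relations over $\Q$ between the coordinates of the germ $(x,w)$.

The triple $(\mathcal D,D,\mathfrak P)$ takes countably many values. By \eqref{eq:omega}, and since there are countably many polynomials over $\Q$, its level sets are measurable. Fix $\theta\ge\max_i\log\rho_i$. There is thus a set $\mathcal Y\subset\overline{\Sigma_\theta}$ of positive measure on which the triple is constant, and whose elements are nonprincipal and satisfy \eqref{eq:rec}.

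Choose a sequence $\m^{(1)},\m^{(2)},\ldots$ in $\Sigma_\theta$ that is strictly increasing in each coordinate. The sets $\mathcal Y+\m^{(a)}$ have the same positive measure and lie in $\overline{\Sigma_{2\theta}}$, so two of them meet. We obtain an ultrafilter $\uu$ and a vector $\m$ of positive integers such that both $\uu$ and $\uu+\m$ belong to $\mathcal Y$. From now on, all germs are taken along this $\uu$, which satisfies (a).

\medskip
\emph{Step 3: an endomorphism of $\E(x)$.} For $s\ge0$, let $x^{(s)}$ be the germ of $\n\mapsto x(\n+s\m)$, and let $w'$ be the germ of $\n\mapsto w(\n+\m)$. Translation by $\m$ identifies the germs along $\uu+\m$ with the germs along $\uu$. It also identifies the two corresponding fields $\E$, because $N(\n+\m)=\rho_1^{m_1}N(\n)$. Since $\uu+\m\in\mathcal Y$, the coordinates of $w'$ lie in $\E$, and there is a $\Q$-isomorphism $\Q(x,w)\to\Q(x^{(1)},w')$ sending $(x,w)$ to $(x^{(1)},w')$. Let $\mathbb L$ and $\mathbb L'$ be the algebraic closures of $\Q(w)$ and $\Q(w')$ in $\E$. Extending our isomorphism to algebraic closures, we get an isomorphism
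$$
\phi:\mathbb L(x)\to\mathbb L'(x^{(1)})\qquad\text{with}\qquad\phi(\mathbb L)=\mathbb L'\,,\quad\phi(x)=x^{(1)}\,.
$$

By the definition of $w$, any subfamily of $x$ that is algebraically dependent over $\E$ is already dependent over $\mathbb L$. Hence $\mathbb L(x)$ and $\E$ are linearly disjoint over $\mathbb L$. For the same reason, $\mathbb L'(x^{(1)})$ and $\E$ are linearly disjoint over $\mathbb L'$. The fields $\mathbb L$ and $\mathbb L'$ have the same finite transcendence degree over $\Q$, and $\E$ is algebraically closed. Thus the restriction of $\phi$ to $\mathbb L$ extends to an automorphism of $\E$. By linear disjointness, this automorphism and $\phi$ combine into an isomorphism $\Phi:\E(x)\to\E(x^{(1)})$.

By Definition~\ref{def}(i), $x^{(s)}$ is the value at $x$ of a rational map defined over $\K$, and $x^{(s+1)}$ is the value of the same map at $x^{(1)}$. Consequently, $\Phi$ is an endomorphism of $\E(x)$, and
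\begin{equation}\label{eq:Phi}
\Phi(\E)=\E\,,\qquad\Phi^s(x)=x^{(s)}\quad(s\ge0)\,.
\end{equation}

\medskip
\emph{Step 4: the extremal block.} Since the $\rho_i$ are pairwise multiplicatively independent, the numbers $\tau_i:=\rho_i^{m_i}$ are pairwise distinct. We renumber the orbits so that $\tau_1<\cdots<\tau_r$. This only changes $N$ by a bounded factor.

For each $i$, choose a transcendence basis $y_i$ of $\E(x_i)$ over $\E$ among the coordinates of $x_i$. Suppose that (b) fails, and let $i\ge2$ be the least index such that the family $(y_1,\ldots,y_i)$ is algebraically dependent over $\E$. Then $y_i$ is nonempty. Let $D'$ be the degree of a relation.

Let $s\ge1$. By \eqref{eq:Phi}, the family $(y_1^{(s)},\ldots,y_{i-1}^{(s)})$ is algebraically independent over $\E$, whereas $(y_1^{(s)},\ldots,y_i^{(s)})$ is a zero of a nonzero polynomial over $\E$ of the same degree $D'$ for all $s$. Taking traces as after \eqref{eq:omega}, we get such a polynomial, of degree at most $D'$, whose coefficients take their values in $\K$. Substituting $y_1^{(s)},\ldots,y_{i-1}^{(s)}$ in it leaves a nonzero polynomial that vanishes at $y_i^{(s)}$. Along $\uu$, the height of its vector of coefficients is at most
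$$
D'\sum_{j<i}h\big(x_j(n_j+sm_j)\big)+o(N)\le C'\tau_{i-1}^{\,s}N\,,
$$
where $C'$ does not depend on $s$. If $g$ is the function attached to $y_i$ and $D'$ in Step~1, we deduce that
$$
\lim_\uu g(n_i+sm_i)\le C''(\tau_{i-1}/\tau_i)^s\,,
$$
where $C''$ does not depend on $s$. The right-hand side tends to $0$, so \eqref{eq:rec} gives $\lim_\uu g(n_i)=0$. By \eqref{eq:omega}, the family $y_i$ is algebraically dependent over $\E$. This contradiction proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

For each $i$, let $\xi_{i,1},\ldots,\xi_{i,s_i}\in\I_{\rho_i}$ be linearly independent over $\Q$. We have to show that the products $\xi_{1,l_1}\cdots\xi_{r,l_r}$ are linearly independent over $\Q$. After replacing each $\rho_i$ with a power, we may assume that the numbers $\xi_{i,l}$ have rate $\rho_i$ and are defined by a single orbit $(x_i(n))$.

Let $\uu$ be the ultrafilter given by Proposition~\ref{prop:free}. Along $\uu$, we have $n_i\to\infty$ and $\rho_i^{n_i}\asymp N$. By Definition~\ref{def}, the coordinates of $x_i$ lie in $\Omega$, and the constant germs $\xi_{i,l}$ are expandable over $x_i$. The coordinates of a nonzero $\lambda\in\E^{s_i}$ have bounded degree and height $o(\rho_i^{n_i})$. Hence Lemma~\ref{lem:liouville} shows that $v(\sum_l\lambda_l\xi_{i,l})<\infty$.

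Since the fields $\E(x_i)$ are free over $\E$, Lemma~\ref{lem:transfer} applies with $\E_0=\E$. Every nontrivial $\Q$-linear combination of the products $\xi_{1,l_1}\cdots\xi_{r,l_r}$ thus satisfies $v<\infty$. In particular, it is nonzero. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:M}}

It remains to check that the numbers occurring in these theorems fall under Definition~\ref{def}.

\begin{lem}\label{lem:cf}
If the sequence of partial quotients of $\xi\in(0,1)$, or its sequence of digits in an integer base $b\ge2$, is $\rho$-substitutive, then $\xi$ has rate $\rho$.
\end{lem}

\begin{proof}
Write this sequence as $\pi(u_0)\pi(u_1)\cdots$, where $u_0u_1\cdots$ is a fixed point of the morphism $\sigma$. We may assume that every letter occurs in this fixed point. According to the case, we associate with a letter $a$ the matrix
$$
\begin{pmatrix}0&1\\1&\pi(a)\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}1&\pi(a)\\0&b\end{pmatrix}.
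$$
Let
$$
M_a(n)=\begin{pmatrix}P'_a&P_a\\Q'_a&Q_a\end{pmatrix}
$$
be the ordered product of the matrices associated with the letters of $\sigma^n(a)$. Its entries are nonnegative integers of size $e^{O(\rho^n)}$, and $Q_a>0$. For letters $a,a'$, set
$$
\alpha_a:=\frac{P_a}{Q_a}\,,\qquad\beta_a:=\frac{Q'_a}{Q_a}\,,\qquad\gamma_{a,a'}:=\frac1{1+\beta_a\alpha_{a'}}\,,\qquad\varepsilon_a:=\frac{\det M_a(n)}{Q_a^2}\,.
$$
The first three numbers lie in $[0,1]$. In both cases $|\varepsilon_a|\le2^{1-|\sigma^n(a)|}$, so that $\varepsilon:=\max_a|\varepsilon_a|\le e^{-c\rho^n}$ for some $c>0$ and all large $n$.

Let $x(n)$ list the entries of the matrices $M_a(n)$ and all the numbers $\alpha_a,\beta_a,\gamma_{a,a'},\varepsilon_a$. The matrix $M_a(n+1)$ is the ordered product of the matrices $M_{a'}(n)$, where $a'$ runs through the letters of $\sigma(a)$. Hence $(x(n))$ is an orbit of rate $\rho$.

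Let $\zeta_l\in[0,1]$ be the number whose expansion is $\pi(\sigma^n(u_lu_{l+1}\cdots))$, and set $\delta_l:=\zeta_l-\alpha_{u_l}$. Then $\zeta_0=\xi$ for every $n$. The matrix $M_a(n)$ acts by the homography $z\mapsto\alpha_a+\varepsilon_az/(1+\beta_az)$, and $M_{u_l}(n)$ sends $\zeta_{l+1}$ to $\zeta_l$. Thus $|\delta_l|\le\varepsilon$ and, with $a=u_l$ and $a'=u_{l+1}$,
\begin{equation}\label{eq:delta}
\delta_l=\frac{\varepsilon_a\gamma_{a,a'}(\alpha_{a'}+\delta_{l+1})}{1+\beta_a\gamma_{a,a'}\delta_{l+1}}\,.
\end{equation}

We claim that for all $j\ge1$ and $l\ge0$ we can write $\delta_l=\Delta_{l,j}+O(\varepsilon^j)$ as $n\to\infty$. Here $\Delta_{l,j}$ is a polynomial in the $\alpha$, $\beta$, $\gamma$ and $\varepsilon_a$, with integer coefficients independent of $n$, and each of its monomials has some degree $k$, $1\le k<j$, in the $\varepsilon_a$ and degree at most $4k-2$ in the other variables.

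For $j=1$, take $\Delta_{l,1}=0$. To obtain $\Delta_{l,j+1}$, substitute $\Delta_{l+1,j}$ for $\delta_{l+1}$ in \eqref{eq:delta}, expand the geometric series, and delete the monomials of degree greater than $j$ in the $\varepsilon_a$. The error is $O(\varepsilon^{j+1})$. Each remaining monomial is a product of $\varepsilon_a\gamma_{a,a'}$, of either $\alpha_{a'}$ or a monomial of $\Delta_{l+1,j}$, and of some factors $\beta_a\gamma_{a,a'}\eta$, where $\eta$ is a monomial of $\Delta_{l+1,j}$. If its degree in the $\varepsilon_a$ is $k$, its degree in the other variables is at most $2+4(k-1)$. This proves the claim.

The polynomials $F_j:=\alpha_{u_0}+\Delta_{0,j}$ have degree at most $5j$, and they satisfy Definition~\ref{def}(iii) with $c/2$ in place of $c$.
\end{proof}

\begin{lem}\label{lem:Mvalues}
Every $M_q$-value belongs to $\I_q$.
\end{lem}

\begin{proof}
Let $f(\alpha)$ be an $M_q$-value. By \cite[Lemma~11.1]{AF}, there are a power $\rho$ of $q$, a vector $\boldsymbol g=(g_1,\ldots,g_m)$ of $M_q$-functions, and a matrix $A(z)\in{\rm GL}_m(\Q(z))$ such that $\boldsymbol g(z)=A(z)\boldsymbol g(z^\rho)$, the matrix $A$ is well-defined and invertible at all the points $\alpha^{\rho^n}$, and $g_1(\alpha)=f(\alpha)$. Recall that $M$-functions converge near the origin and have their coefficients in a number field.

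Set $\Pi_n:=A(\alpha)A(\alpha^\rho)\cdots A(\alpha^{\rho^{n-1}})$. Then $x(n):=(\alpha^{\rho^n},\Pi_n)$ is an orbit of rate $\rho$, the entries of $\Pi_n$ have modulus $e^{O(\rho^n)}$, and $\boldsymbol g(\alpha)=\Pi_n\,\boldsymbol g(\alpha^{\rho^n})$. In the first coordinate of this identity, replace $\boldsymbol g$ with its Taylor polynomial of degree $j+j_0$, where $j_0$ is a sufficiently large fixed integer. This yields polynomials $F_j$ satisfying Definition~\ref{def}(iii).
\end{proof}

We can now conclude. A $\rho$-substitutive sequence has $O(L)$ factors of length $L$. Indeed, let $n$ be the least integer such that $|\sigma^n(a)|\ge L$ for all letters $a$. Every factor of length $L$ of the fixed point then occurs in one of the words $\sigma^n(aa')$, which have length $O(L)$.

On the other hand, suppose that the sequence of partial quotients, or of base-$b$ digits, of a real algebraic number is not eventually periodic. Then the number of its factors of length $L$, divided by $L$, tends to infinity. This is \cite[Theorem~1.1]{Bu13} for partial quotients and \cite[Theorem~1]{AB} for digits. Hence the numbers $\xi_i$ of Theorem~\ref{thm:main} and the number $\xi$ of Theorem~\ref{thm:M} are transcendental.

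\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma~\ref{lem:cf}, the powers of $\xi_i$ belong to $\I_{\rho_i}$. They are linearly independent over $\Q$, since $\xi_i$ is transcendental. By Theorem~\ref{thm:general}, the monomials in $\xi_1,\ldots,\xi_r$ are linearly independent over $\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}]
Consider finitely many of the $M_q$-values in the statement. By Lemma~\ref{lem:Mvalues}, they lie in the algebra $\mathbf A$ generated by some $\I_{q_1},\ldots,\I_{q_s}$. We keep one $q_j$ in each class of multiplicative dependence, so that $\rho,q_1,\ldots,q_s$ are pairwise multiplicatively independent. By Theorem~\ref{thm:general}, the algebras $\I_\rho$ and $\mathbf A$ are linearly disjoint over $\Q$. The powers of $\xi$ lie in $\I_\rho$ and are linearly independent over $\Q$. They are therefore linearly independent over $\mathbf A$, and $\xi$ is transcendental over its field of fractions.
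\end{proof}

\end{document}
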